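# The $p$-adic Beilinson formula for CM fields

Claude

*Autonomous unpublished manuscript*

**Résumé.** Soient $K$ un corps CM, $F$ son sous-corps totalement réel maximal et $\chi$ le caractère de $K/F$. Pour tout nombre premier $p$ et tout entier pair $n\ge2$, on exprime la valeur en $n$ de la fonction $L$ $p$-adique de $\chi$ au moyen du régulateur $p$-adique de $K_{2n-1}(K)$, sans supposer la conjecture de Leopoldt.

**Abstract.** Let $K$ be a CM field, $F$ its maximal totally real subfield and $\chi$ the character of $K/F$. For every prime $p$ and every even $n\ge 2$, we express the value at $n$ of the $p$-adic $L$-function of $\chi$ through the $p$-adic regulator of $K_{2n-1}(K)$, with the same rational number as in Borel's theorem (Theorem 6.1). Leopoldt's conjecture is not assumed. We realize the regulator as the residue of an Eisenstein cocycle on a light cone (Proposition 3.3), and we show that this residue is determined by zeta values at $s=0$ (Proposition 5.2). This proves the formula conjectured by Perrin-Riou and by Besser, Buckingham, de Jeu and Roblot for these motives (Corollary 6.2).

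## 1. Introduction

Let $K/F$ be a CM extension with character $\chi$, and let $n\ge2$ be even. Borel's theorem [Bo] expresses $L(n,\chi)$ through the regulator of $K_{2n-1}(K)$. Perrin-Riou's conjectures [PR] predict the same formula for the $p$-adic $L$-function. Besser, Buckingham, de Jeu and Roblot [BBJR] made this prediction explicit. They deduced it from Coleman's work [Cole] for motives that are abelian over $\mathbb Q$, and they tested it numerically in some other cases. The abelian proof uses cyclotomic elements, which have no known analogue over a general $F$. To our knowledge the general case has remained open.

In this article we prove the formula for all $K$, $n$ and $p$ (cf. Theorem 6.1). In the notation of §2.4, there is a single $c\in\mathbb Q^\times$ such that
$$L(n,\chi)\,\mathfrak D=c\,\mathrm{Reg}_\infty,\qquad L_p(n,\chi\omega_p^{1-n})\,\mathfrak D=c\prod_{\mathfrak p\mid p}\Big(1-\frac{\chi(\mathfrak p)}{N\mathfrak p^{n}}\Big)\mathrm{Reg}_p .$$

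The proof counts lattice points in the light cone of a quadratic space of signature $(1,2n-1)$ over $F$. By Siegel's mass formula, the counting series is essentially $L(s,\chi)\zeta_F(s-n+1)$. Its residue at $s=n$ is a hyperbolic volume, hence a regulator, as in [Bo] and [Go]. The same holds $p$-adically, by an extension of Colmez's residue formula [Colm].

This argument alone would multiply both sides of the formula by the $p$-adic regulator of the units of $F$, whose non-vanishing is Leopoldt's conjecture. The main point is to avoid that factor. We recover the residue modulo $p^k$ from one value of the counting series at $s=0$, twisted at auxiliary primes of Taylor–Wiles type (cf. Proposition 5.2). A second difficulty comes from the cusps, and is handled by Lemma 4.1.

Our cocycle is a version, relative to the cusps, of Hill's Shintani cocycle [Hi]. It is smoothed as in Cassou-Noguès [CN] and Steele [St], and is a polyhedral counterpart of the topological polylogarithm of [BKL]. The covering in §3.3 follows [BHYY]. The homological treatment of vanishing Euler factors goes back to Spieß [Sp], and we use a theorem of Dasgupta and Spieß [DS].

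The conjecture of [BBJR] also asserts that $\mathrm{Reg}_p\neq0$. We obtain this only for all but finitely many $n$ (cf. Corollary 6.3).

The article is arranged as follows.

- Part 2: We introduce the cones, the regulators and Siegel's formula.
- Part 3: We define the Eisenstein functional and compute its residue, at infinity and at $p$.
- Part 4: We construct the cycles on which it is evaluated.
- Part 5: We prove the rigidity statement that replaces Leopoldt's conjecture.
- Part 6: We compare the light cone with the positive cone of $F$ and deduce the theorem.

**Notation.**

| Symbol | Meaning |
|---|---|
| $d$, $O$, $N$, $d_F$ | the degree, integers, norm and discriminant of $F$ |
| $R$, $\omega_p$ | the ring $\mathbb Z_{(p)}$ and the Teichmüller character |
| $*$ | one of the places $\infty,p$; we fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\mathbb C_p$ |
| $\tau_1,\dots,\tau_d$ | embeddings $K\to\overline{\mathbb Q}$ with distinct restrictions to $F$ |
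| $\mathcal L_\infty$ | $L(n,\chi)$ |
| $\mathcal L_p$ | $L_p(n,\chi\omega_p^{1-n})\prod_{\mathfrak p\mid p}(1-\chi(\mathfrak p)N\mathfrak p^{-n})^{-1}$ |

Complexes are homological, and $[A\to B]$ lies in degrees $1$ and $0$.

## 2. Geometric data

### 2.1 Two cones

Put $V=F^2\oplus K\oplus F^{2n-4}$, with the lattice $\Lambda_0=O^2\oplus O_K\oplus O^{2n-4}$ and the form
$$Q(a,b,y,z)=ab-N_{K/F}(y)-z_1^2-\dots-z_{2n-4}^2 .$$
This form has discriminant character $\chi$, and signature $(1,2n-1)$ at each real place. Let $G=SO(V)$ and $v_0=(1,1,0,0)$. Let $\mathcal C\subset V_{\mathbb R}$ be the component of $\{Q\gg0\}$ containing $v_0$, and let $\mathcal W$ be the set of isotropic $F$-lines.

We also use a second set of data: $V'=F$, $\Lambda_0'=O$, $Q'(m)=m$, $G'=1$, $v_0'=1$, $\mathcal W'=\emptyset$, and the totally positive cone $\mathcal C'$. Here $a\in F^\times$ acts on $V'$ by $a^2$. Thus $Q(ax)=a^2Q(x)$ in both cases.

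**Convention 2.1** – The definitions of §§2.1–2.3 and all of Part 3 apply to both cases. A prime marks the second case.

Put $P=N\circ Q$, $r=\dim_{\mathbb Q}V$, $\delta=\deg P$ and $s_0=r/\delta$. So $s_0=n$ and $s_0'=1$. With $D=(2n-1)d$ we have $r=D+d$ and $r'=d$.

Two nonzero rational vectors of $\overline{\mathcal C}$ have totally positive scalar product unless they lie on one isotropic line. This gives the following fact.

**(2.1)** *If $v_1,\dots,v_m\in V\cap\overline{\mathcal C}$ are nonzero and not all in one $W\in\mathcal W$, then $P(\sum t_iv_i)$ has non-negative coefficients and involves every $t_i$.*

### 2.2 Groups and test functions

Let $S$ consist of $2$, $p$ and the rational primes ramified in $K$. Let $\mathbb A$ be the ring of finite adeles of $\mathbb Q$ outside $S$. Put $Z=\prod_{\ell\in S}(1+\ell^2O_\ell)$, with $p$-component $Z_p\simeq\mathbb Z_p^d$. Let $\mathcal H\subset G(F_S)$ be the principal congruence subgroup of level $\prod_{\ell\in S}\ell^2$. Define
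$$T=F_+^\times\cap Z,\quad U=T\cap O^\times,\quad H_0=G(F)\cap G(F_{\mathbb R})^0\mathcal H,\quad H=T\times H_0 .$$
For $h=(a,g)\in H$ put $P(h)=N(a)^2$, so that $P(hx)=P(h)P(x)$.

The set $\Omega=Z\mathcal Hv_0\subset V_S$ is compact, open and $H$-stable. For $x\in\Omega$, let $z(x)\in Z_p$ be the $p$-component of the square root of $Q(x)$ in $Z$.

Let $\mathcal S$ be the module of locally constant, compactly supported functions $V_{\mathbb A}\to R$, with the action
$$(h\phi)(x)=P(h)^{s_0}\phi(h^{-1}x).$$
The integral $\int:\mathcal S\to R$, normalized by $\int 1_{\Lambda_0}=1$, is $H$-invariant. Let $\mathcal S^0$ be its kernel.

Finally, $T$ acts by translation on $\mathcal A=C(Z_p,\mathbb Z_p)$, on the submodule $\mathcal A^{lc}$ of locally constant $R$-valued functions, and on $\mathcal A_k=\mathcal A/p^k$.

### 2.3 Periods of invariant forms

Let a group act on a real convex domain, or analytically on an open $p$-adic polydisc. Map a free resolution equivariantly to the acyclic complex of singular chains. Integrating a closed invariant form $\alpha$ then gives a period $\int^*_y\alpha$ for each class $y$ in the homology of the group.

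In the $p$-adic case, simplices are given by overconvergent power series in barycentric coordinates and are integrated term by term (cf. [Ha], [Ta]). The integrals of monomials have polynomial $p$-adic growth, so the formulas of Stokes and Fubini hold. In both cases, periods commute with equivariant maps and turn wedge products into cup products.

The group $H$ acts on $\mathcal C$ and on the residue polydisc $\mathbb D\subset V\otimes\mathbb C_p$ of $v_0$. Let $dx$ be a rational volume form for which the set $\{x\in V\cap\Omega: 1_{\Lambda_0}(x)=1\}$ has density one. With $\mathcal E$ the Euler vector field, put
$$\mu=P^{-s_0}dx,\qquad \omega=\delta^{-1}\iota_{\mathcal E}\mu .$$
These forms are closed and invariant, and $\mu=d\log P\wedge\omega$.

On $V\otimes_{F,\tau_i}\overline{\mathbb Q}$, put $\eta_i=Q^{-n}\iota_{\mathcal E}dx_i$, where $dx_i$ comes from an $F$-basis of $V$. Let $\eta=\eta_1\wedge\dots\wedge\eta_d$. Since $Q^{-n}dx_i=\frac12d\log Q\wedge\eta_i$, there is $\kappa\in\mathbb Q^\times\sqrt{d_F}$ such that
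$$\mu=\kappa\,Q^*\mu'\wedge\eta,\qquad \omega=\kappa\,Q^*\omega'\wedge\eta.$$
For $\zeta\in H_D(H_0,\mathbb Q)$, and a class $y$ of $T$ of the appropriate degree, it follows that
$$\int^*_{y\times\zeta}\mu=\kappa\int^*_y\mu'\int^*_\zeta\eta,\qquad \int^*_{y\times\zeta}\omega=\kappa\int^*_y\omega'\int^*_\zeta\eta. \tag{2.2}$$

### 2.4 Regulators

Let $b=\operatorname{tr}(g^{-1}dg)^{2n-1}$ on $GL_M$. The periods of $\frac12b$ on the cone of positive Hermitian matrices define a class $b_\infty$ on $GL_M(\mathbb C)$. For a $p$-adic ring of integers $\mathcal O$, the periods of $b$ on the residue polydisc of $1$ define a conjugation-invariant class on the congruence subgroup, hence a class $b_p$ on $GL_M(\mathcal O)$.

Both classes are additive under block sums. They are therefore stable and primitive, and define maps $r_\infty$ and $r_p$ on $K_{2n-1}$. Up to nonzero rational factors depending only on $n$, these are Beilinson's regulator [Bu] and the syntomic regulator [HK], [Ta].

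By Borel, $K_{2n-1}(K)_{\mathbb Q}$ has dimension $d$, and complex conjugation acts on it by $-1$. Choose a basis $(\xi_j)$ of it, and a $\mathbb Q$-basis $(y_j)$ of $K^-=\{y\in K:\bar y=-y\}$. Put
$$\mathrm{Reg}_*=\det\big(r_*(\tau_i\xi_j)\big),\qquad \mathfrak D=\det(\tau_iy_j).$$

**Lemma 2.2** – *For $\zeta\in H_D(H_0,\mathbb Q)$ there is $c(\zeta)\in\mathbb Q$ such that $\kappa\int^*_\zeta\eta=c(\zeta)\,\mathrm{Reg}_*/\mathfrak D$ for both $*=\infty$ and $*=p$.*

*Proof* – The Hodge star makes $\wedge^nV$ a $K$-vector space. This gives a representation $\rho$ of $G$ over $K$, and we may assume $\rho(H_0)\subset GL_M(O_{K,(p)})$. A reflection exchanges $\rho$ and $\bar\rho$.

The part of $H^{2n-1}(\mathfrak{so}_{2n})$ on which a reflection acts by $-1$ is a line. It is spanned by the transgression of the Pfaffian, and also by the pull-back of the volume form of $\{Q=1\}$. The characters of $\rho$ and $\bar\rho$ differ by $\pm\prod(e^{x_j}-e^{-x_j})$, whose term of degree $n$ is a nonzero multiple of the Pfaffian. Hence there is $\alpha\in K^-\setminus\{0\}$ such that, in Lie algebra cohomology,
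$$(\tau_i\rho)^*b-(\bar\tau_i\rho)^*b=\tau_i(\alpha)\,\eta_i .$$

The same identity holds in $H^{2n-1}(H_0)$ with $b_*$ in place of $b$. For $*=p$, restrict to a subgroup of finite index lying in a small polydisc subgroup. For $*=\infty$, note that $b$ is primitive and that transposition multiplies it by $(-1)^{n-1}=-1$. The pull-back of $\frac12b$ by $g\mapsto g\,{}^t\bar g$ therefore has Lie algebra class $\frac12(b-\bar b)$. This suffices, because an invariant top form on odd-dimensional hyperbolic space is determined by its Lie algebra class.

Let $\xi_j^\vee$ be the rational primitive classes on $GL(O_{K,(p)})$ dual to the $\xi_j$. Then
$$\tau_i^*b_*-\bar\tau_i^*b_*=2\sum_jr_*(\tau_i\xi_j)\,\xi_j^\vee.$$
Taking the cup product over $i$ gives
$$\prod_i\tau_i(\alpha)\int_\zeta^*\eta=2^d\,\mathrm{Reg}_*\,\langle\xi_1^\vee\cdots\xi_d^\vee,\rho_*\zeta\rangle .$$
Finally, $\mathfrak D\in\mathbb Q^\times\sqrt{d_F}\prod_i\tau_i(\alpha)$. $\square$

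### 2.5 Siegel's formula

Let $\mathfrak q$ be a prime of $F$ outside $S$, with norm $q$ and uniformizer $\varpi$. For a test function $\phi$ on $V_{\mathfrak q}$, let $\mathcal K\phi$ be the density on $F_{\mathfrak q}^\times$ of the measure $Q_*(\phi\,dx)$, divided by $1-\chi(\mathfrak q)q^{-n}$. Put
$$(Y_\alpha\varphi)(m)=|\alpha|^{n-1}\varphi(\alpha^{-1}m).$$
For a self-dual lattice $\Lambda$, the classical formula for local densities and a change of variables give
$$\mathcal K1_\Lambda=\sum_{i\ge0}\chi(\mathfrak q)^iY_\varpi^i1_{O_{\mathfrak q}},\qquad \mathcal K\big(\phi(\alpha^{-1}\cdot)\big)=Y_{\alpha^2}\mathcal K\phi. \tag{2.3}$$
We extend $\mathcal K$ to $\mathcal S$ by taking the product over $\mathfrak q$.

Let $\mathrm{Lat}=G(F_{\mathbb A})\Lambda_0$ be the set of self-dual lattices in $V_{\mathbb A}$. Let $\Gamma_\Lambda$ be the stabilizer of $\Lambda$ in $H_0$; it is torsion-free. Let $(\phi_\Lambda)_{\Lambda\in\mathrm{Lat}}$ be a $G(F_{\mathbb A})$-equivariant family in $\mathcal S$. For $m\in F_+^\times\cap Z^2$, Siegel's formula reads
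$$\sum_{\Lambda\in H_0\backslash\mathrm{Lat}}\ \sum_{\substack{x\in\Gamma_\Lambda\backslash(V\cap\mathcal C\cap\Omega)\\ Q(x)=m}}\phi_\Lambda(x)=c_0\,N(m)^{n-1}\,\mathcal K\phi_{\Lambda_0}(m), \tag{2.4}$$
where $c_0$ is independent of $m$ and of the family. This follows from Witt's theorem, weak approximation, and the fact that the definite groups $SO(x^\perp)$ all have Tamagawa number $2$ [We]. The factor at $S$ is constant because $\Omega$ is $Z$-stable. Taking $m=1$ and $\phi_\Lambda=1_\Lambda$ shows that $c_0$ is a positive integer.

## 3. The Eisenstein functional and its residue

### 3.1 Perturbed cones

Let $X$ be the set of $\mathbb Q$-bases $(b_0,\dots,b_{r-1})$ of $V$ whose *leading vector* $b_0$ lies in $\overline{\mathcal C}$. The group $H$ acts freely on $X$. Define $X_W$ by the condition $b_0\in W$, and $X_0$ by the condition $b_0\in\mathcal C\cap\mathbb D$. Let $C_\bullet(X)$ be the complex of ordered tuples of elements of $X$.

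Order $\mathbb R(\varepsilon_1,\dots,\varepsilon_r)$ so that $\varepsilon_i$ is positive and infinitely small over $\mathbb R(\varepsilon_1,\dots,\varepsilon_{i-1})$. Let $\sigma\in X^r$ have leading vectors $v_1,\dots,v_r$. From its $i$-th basis, form $w_i=\sum_j\varepsilon_i^jb_j$. Any independent family of real vectors is completed to a basis by any choice of the right number of $w_i$.

Following [Hi], put $c(\sigma)(x)=\operatorname{sign}dx(w_1,\dots,w_r)$ if all coordinates $\lambda_i(x)$ of $x$ in the basis $(w_i)$ are positive, and $c(\sigma)(x)=0$ otherwise. The map $c$ is $H$-equivariant. It vanishes on boundaries, since the leading vectors lie in an open half-space.

**Lemma 3.1** – *Let $j$ be minimal such that $v_j,\dots,v_r$ are independent. Then $\pm c(\sigma)$ is the indicator function of a union of open faces of the cone on $v_j,\dots,v_r$. If $j=1$, this union contains the open cone.*

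*Proof* – Write $\lambda_i=\mathrm{Det}_i/\mathrm{Det}$ by Cramer's rule. Suppose first that $x\notin\langle v_j,\dots,v_r\rangle$. Setting $\varepsilon_{j-1}=\dots=\varepsilon_r=0$ kills $\mathrm{Det}$ but not $\mathrm{Det}_{j-1}(x)$, so $\lambda_{j-1}(x)$ is infinitely large. Applying a linear form positive on $\overline{\mathcal C}\setminus0$ shows that the $\lambda_i(x)$ are not all positive.

Now let $x=\sum_{l\ge j}t_lv_l$. The polynomial $\mathrm{Det}$ survives $\varepsilon_j=\dots=\varepsilon_r=0$, so $\lambda_i(v_l-w_l)$ is infinitesimal. Thus $\lambda_i(x)$ has the sign of $t_i$ whenever $t_i\neq0$.

For $i\ne l$, the polynomial $\mathrm{Det}_i(v_l)$ is divisible by $\varepsilon_l$ and survives $\varepsilon_{l+1}=\dots=\varepsilon_r=0$. So each remaining $\lambda_i(x)$ has the sign of $t_l\lambda_i(v_l)$, where $l$ is least with $t_l\neq0$. All signs therefore depend only on those of the $t_l$. $\square$

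### 3.2 Sums over cones

The ring $R[V]$ acts on functions by $([w]g)(x)=g(x-w)$, with transpose $([w]^*f)(x)=f(x+w)$. Call $g:V\to R$ *summable* if $\nu g$ has finite support for some $\nu\in R[V]$ whose augmentation $\deg\nu$ is a unit. In that case put
$$E(g)=(\deg\nu)^{-1}\sum_x(\nu g)(x).$$
This is independent of $\nu$, linear in $g$, and invariant under affine automorphisms of $V$.

Say that $\phi\in\mathcal S$ is *balanced along* a vector or subspace of $V$ if its integral over each coset of the corresponding $\mathbb A$-submodule is zero.

**Lemma 3.2** – *Let $v_1,\dots,v_m\in V\cap\overline{\mathcal C}$ be independent, and let $\phi$ be balanced along each $v_i$. Let $g$ be the restriction of $1_\Omega\phi$ to the open cone on the $v_i$.*

*For every locally constant $f:V_p\to R$, the function $gf$ is summable, so $f\mapsto E(gf)$ extends to a $\mathbb Z_p$-valued measure. For such $f$, the series $\sum gfP^{-s}$ extends to an entire function, whose value at $s=-j$ is $E(gfP^j)$ for each integer $j\ge0$.*

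*Proof* – If the cone lies in some $W$, then $g=0$. Otherwise (2.1) applies. Absorb $f$ into $g$.

Choose positive rational multiples $w_i$ of $v_i$ that are highly divisible at $S$ and have large denominators outside $S$. Choose a sufficiently divisible integer $M$ prime to $S$, and put $\nu_i=\sum_{0\le l<M}[lw_i]$. Since $\phi$ is balanced, $\nu_i$ kills $1_\Omega\phi f$. So the $i$-th cone coordinate $t_i$ is bounded on the support of $\nu_ig$. For $\nu=\prod\nu_i$, the function $\nu g$ has finite support.

The $w_i$ topologically generate a pro-$p$ subgroup of $V_p$, so $\nu^*$ is invertible on continuous functions. For continuous $f_1$, translation invariance gives
$$E(gf_1)=\sum_x(\nu g)(x)\,(\nu^{*-1}f_1)(x). \tag{3.1}$$

Put $\alpha_i=1-\nu_i/M$, which is divisible by $1-[w_i]$. For large $A$, write $1=\alpha_i^A+\nu_i\beta_i$ with $\beta_i$ a polynomial in $[w_i]$. Expanding the product over $i$ gives
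$$\sum gP^{-s}=\sum_{J\subset\{1,\dots,m\}}\ \sum_x\Big(\prod_{i\notin J}\nu_i\beta_i\,g\Big)(x)\,\Big(\prod_{i\in J}\alpha_i^{*A}P^{-s}\Big)(x).$$
By (2.1), the last factor is $O(P^{-\operatorname{Re}s}\prod_{i\in J}t_i^{-A})$, and the coordinates outside $J$ are bounded. Letting $A$ grow gives the continuation.

At $s=-j$, with $A>j\delta$, only $J=\emptyset$ contributes. Moreover, $\prod\beta_i^*$ inverts $\nu^*$ on $P^j$. We conclude by (3.1). $\square$

### 3.3 Definition of the functional

Let $\mathcal S_W\subset\mathcal S^0$ consist of the functions balanced along $W$. Consider the complexes of $H$-modules
$$\mathbf S^0=\Big[\bigoplus_W\mathcal S_W\to\mathcal S^0\Big]\ \subset\ \mathbf S=\Big[\bigoplus_W\mathcal S_W\to\mathcal S\Big]\ \subset\ \mathbf S^+=\Big[\bigoplus_W\mathcal S\to\mathcal S\Big].$$
The integral identifies $\mathbf S/\mathbf S^0$ with $R$. We denote the resulting connecting maps in group homology by $\partial$.

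Let $B^+=C_\bullet(X)\otimes\mathcal S$. Let $B^0$ be spanned by the $\sigma\otimes\phi$ with $\phi$ balanced along all leading vectors of $\sigma$. Put $B=B^0+C_\bullet(X_0)\otimes\mathcal S$.

Adjoin the roots of unity of order prime to $S$ and take Fourier transforms. Then $B^0$ becomes the Čech complex of compactly supported functions for the covering of $V_{\mathbb A}^\vee\setminus0$ by the open sets $\{\xi:\xi(b_0)\ne0\}$. So $B^0$ resolves $\mathcal S^0$. In the same way, its part supported on $X_0$ resolves $\mathcal S^0$, and its part supported on $X_W$ resolves $\mathcal S_W$.

Consequently, modulo the simplices contained in a single $X_W$, the complexes $B^0\subset B\subset B^+$ are equivariantly quasi-isomorphic to $\mathbf S^0\subset\mathbf S\subset\mathbf S^+$.

In degree $r-1$, attach to $\sigma\otimes\phi\otimes f$ the function $g=c(\sigma)\,1_\Omega\,\phi\cdot(f\circ z)$. This assignment kills boundaries and simplices contained in an $X_W$. By Lemmas 3.1 and 3.2, the rule $g\mapsto E(gP^{-s_0})$ defines
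$$\mathrm{Eis}:H_{r-1}(H,\mathbf S^0\otimes\mathcal A)\to\mathbb Z_p,$$
and likewise a map modulo $p^k$ with $\mathcal A_k$ in place of $\mathcal A$.

For $U_1\subset U$, the rule $g\mapsto\sum gP^{-s}$ defines a Dirichlet series $\mathrm{Dir}(y,s)$ for each $y\in H_{r-1}(U_1\times H_0,\mathbf S^+\otimes\mathcal A^{lc})$. If $y$ has coefficients in $\mathbf S^0\otimes\mathcal A^{lc}$, then
$$\mathrm{Dir}(y,-j)=\mathrm{Eis}\big(N^{2(s_0+j)}y\big)\qquad(j\ge0), \tag{3.2}$$
where $N$ is viewed as a $U$-invariant element of $\mathcal A$.

### 3.4 The residue

**Proposition 3.3** –

*a) Let $y\in H_{r-1}(U\times H_0,\mathbf S)$ have image $\bar y$ in $H_{r-1}(U\times H_0,R)$. Then*
$$\lim_{s\to s_0^+}(s-s_0)\,\mathrm{Dir}(y,s)=\int^\infty_{\bar y}\omega.$$

*b) For $y\in H_r(H,R)$ we have $\mathrm{Eis}(\partial y\otimes1)=\int^p_y\mu$.*

*Proof* – a) Represent $y$ in $B$. The terms in $B^0$ give entire functions. For $\sigma\in X_0^r$, counting the lattice points with $P\le t$ shows that $\sigma\otimes\phi$ contributes $\int\phi\cdot\int_\sigma\omega$.

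b) We extend $E$ to unbalanced functions. Treat $\varepsilon=s-s_0$ as a formal variable. Let $\mathcal O_m$ be $P^{-\varepsilon}$ times the space of Laurent series in $\varepsilon$ whose coefficients are analytic on $\mathbb D$ and homogeneous of degree $m$.

For $v\in V\cap\mathbb D$, take integral coordinates $(t,u)$ in which $v=(1,0)$. Elements of $\mathcal O_m$ expand in the terms $t^{m-|a|-\delta\varepsilon}u^a$, and $\partial_v=\partial/\partial t$. Hence $\partial_v:\mathcal O_m\to\mathcal O_{m-1}$ is bijective. Its inverse creates no pole in $\varepsilon$ if $m<0$. For $m=0$, and $\Psi\in\mathcal O_{-1}$ without pole, $\partial_v^{-1}\Psi$ has at most a simple pole, with constant residue $-\Psi(v)/\delta$.

Consider positive rational multiples $w=tv$, with $v\in V\cap\mathcal C\cap\mathbb D$ and $|t|_p<1$. The Volkenborn operator $\mathcal V_w=\sum B_l\partial_w^l/l!$, where the $B_l$ are the Bernoulli numbers, converges on $\mathbb D$. It satisfies $([w]^*-1)\mathcal V_w=\partial_w$.

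Suppose $g$ is supported in $\mathbb D$ and $\prod(1-[w_i])g$ has finite support, for some list of such vectors $w_i$. Put
$$E_s(g)=\sum_x\Big(\prod_i(1-[w_i])g\Big)(x)\,\Big(\prod_i(-\mathcal V_{w_i})\prod_i\partial_{w_i}^{-1}P^{-s}\Big)(x).$$
Lengthening the list does not change this expression, so $E_s$ is well defined and linear. In the situation of Lemma 3.2, it equals $E(gP^{-s})$ by (3.1).

Write $E_s(\sigma\otimes\phi)=E_s(c(\sigma)1_\Omega\phi)$ on $C_{r-1}(X_0)\otimes\mathcal S$. This kills boundaries and satisfies
$$E_s(h\sigma\otimes h\phi)=P(h)^{-\varepsilon}E_s(\sigma\otimes\phi).$$

Only cones of dimension $r$ can give a pole. If $\Psi$ is homogeneous of degree $1-m$, Euler's relation and Stokes' formula give
$$\int_{[v_1,\dots,v_m]}\partial_{v_1}\Psi\,dt=-\int_{[v_2,\dots,v_m]}\Psi\,dt,$$
where $dt$ is the standard measure in barycentric coordinates. Iterating, we find that the residue of $\prod\partial_{v_i}^{-1}P^{-s}$ is
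$$(-1)^r\delta^{-1}\int_{[v_1,\dots,v_r]}P^{-s_0}dt.$$
The sum of $1_\Omega\phi$ over a period parallelepiped is $\int\phi$ times its volume. Therefore
$$E_s(\sigma\otimes\phi)=\frac1\varepsilon\int\phi\cdot\int_\sigma^p\omega+O(1).$$
In particular, $E_s$ is regular on $C_{r-1}(X_0)\otimes\mathcal S^0$, and its value at $\varepsilon=0$ computes $\mathrm{Eis}$ there.

Represent $y$ by a chain of $C_r(X_0)$ with boundary $\sum(h_i-1)y_i$. Choose $\phi$ with $\int\phi=1$. Then $\partial y$ is represented by $\sum y_i\otimes(h_i^{-1}\phi-\phi)$. Since $E_s$ kills boundaries, its value on this cycle is
$$\sum_i(P(h_i)^\varepsilon-1)\,E_s(h_iy_i\otimes\phi).$$
At $\varepsilon=0$ we get $\sum\log_pP(h_i)\int^p_{y_i}\omega$. This is $\int_y^p\mu$, by Stokes' formula for $\log_pP\cdot\omega$. $\square$

## 4. Construction of cycles

### 4.1 The cusps

Fix primes $\mathfrak l_1,\mathfrak l_2$ of $F$ outside $S$ whose norms $\ell_1,\ell_2$ are distinct rational primes greater than $d+1$. Write $\mathfrak l=\mathfrak l_1$ and $\ell=\ell_1$.

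Recall that the neighbours at $\mathfrak q$ of a self-dual lattice $\Lambda$ correspond to the isotropic lines of $\Lambda/\mathfrak q\Lambda$. Given $W\in\mathcal W$, let $g_+\Lambda$ be the neighbour at $\mathfrak l$ in the direction of $W$. Let $g_-\Lambda$ be the formal sum of the lattices $\Lambda'$ with $g_+\Lambda'=\Lambda$. These are the $\ell^{2n-2}$ neighbours in directions not orthogonal to $W$.

**Lemma 4.1** – *The function*
$$1_{g_+\Lambda}-\ell\,1_\Lambda+\ell^2\big(\ell\,1_{\mathfrak lg_-\Lambda}-\ell^{2n-2}1_{\mathfrak l\Lambda}\big)$$
*has integral zero over every coset of $W_{\mathfrak l}$.*

*Proof* – Write $\Lambda_{\mathfrak l}=O_{\mathfrak l}e\oplus\Lambda_1\oplus O_{\mathfrak l}f$, with $(e,f)$ a hyperbolic pair and $e\in W$. Let $[i,j]$ be the indicator function of $\mathfrak l^i\Lambda_1\oplus\mathfrak l^jf$ in $V_{\mathfrak l}/W_{\mathfrak l}$. The directions occurring in $g_-\Lambda$ are $f+y-Q(y)e$, with $y\in\Lambda_1/\mathfrak l\Lambda_1$. Integration along $W$ sends the four indicator functions, in the order written, to
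$$\ell[0,1],\qquad[0,0],\qquad\ell^{-2}\big([0,0]-[0,1]+\ell^{2n-2}[1,1]\big),\qquad\ell^{-1}[1,1].$$
The stated combination of these is zero. $\square$

Let $\overline{\mathfrak H}$ be the Borel–Serre bordification [BS] of $\mathcal C\cap\{Q=1\}$. Its boundary components are indexed by $\mathcal W$. The quotient
$$\mathcal Y=H_0\backslash(\overline{\mathfrak H}\times\mathrm{Lat})$$
is a compact oriented $D$-manifold, and each of its components has nonempty boundary. With $\mathcal I=R[\mathrm{Lat}]$, we have $H_\bullet(H_0,\mathcal I)=H_\bullet(\mathcal Y)$ and $H_\bullet(H_0,\bigoplus_W\mathcal I)=H_\bullet(\partial\mathcal Y)$. Define
$$\mathbf J=\Big[\bigoplus_W\mathcal I\to\mathcal I^2\Big],\qquad \Lambda\mapsto\big((g_+-\ell)\Lambda,\ \ell^2(\ell g_--\ell^{2n-2})\Lambda\big).$$
Then $H_i(H_0,\mathbf J)=0$ for $i>D$, and $H_D(H_0,\mathbf J)$ is the kernel of $H_{D-1}(\partial\mathcal Y)\to H_{D-1}(\mathcal Y)^2$.

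On $\partial\mathcal Y$, the map $g_+$ is a covering of degree $\ell^{2n-2}$ and $g_-$ is its transfer. They multiply $[\partial\mathcal Y]$ by $\ell^{2n-2}$ and by $1$, respectively. So $[\partial\mathcal Y]$ defines a class
$$o\in H_D(H_0,\mathbf J).$$
Its image in $H_D(\mathcal Y,\partial\mathcal Y)^2$ is determined by its boundary, and equals
$$(\ell^{2n-2}-\ell)\,\big([\mathcal Y],-\ell^2[\mathcal Y]\big). \tag{4.1}$$

For $\mathfrak q\neq\mathfrak l$, put $t_{\mathfrak q}\Lambda=\sum(\Lambda'-\Lambda)$, summed over the neighbours at $\mathfrak q$. These operators commute and act on $\mathbf J$. They kill $o$, because the neighbour relation is symmetric.

### 4.2 Auxiliary primes

Let $\Sigma$ be a finite set of primes $\mathfrak q=(\varpi_{\mathfrak q})$, prime to $\ell_1\ell_2$, with $\varpi_{\mathfrak q}\in T$. Put $T_\Sigma=U\times\prod\varpi_{\mathfrak q}^{\mathbb Z}$.

Fix $\mathfrak q\in\Sigma$, and write $F_{\mathfrak q}^\times/\pm(1+\mathfrak q)=\varpi^{\mathbb Z}\times\Delta_{\mathfrak q}$. Let $\alpha\in F_{\mathfrak q}^\times$ act by $[\alpha]\phi=|\alpha|^{-2n}\phi(\alpha^{-1}\cdot)$. Put $e_\Lambda=1_\Lambda$. Let $u_\Lambda$ be the restriction of
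$$1_{\Lambda\cap\{\operatorname{ord}Q\le1\}}+\chi(\mathfrak q)q^{n-1}1_{\mathfrak q\Lambda\cap\{\operatorname{ord}Q=2\}}$$
to the set where $Q\in\varpi^{\mathbb Z}\{1,a\}(1+\mathfrak q)$, for a fixed non-square unit $a$. Finally, put
$$\Pi=(1-q^{-2n}[\varpi])(1-q^{-2}[\varpi]).$$
The next lemma is a form of Eichler's commutation relation [Ei].

**Lemma 4.2** – *We have*
$$\Pi e_\Lambda-\sum_{\gamma\in\Delta_{\mathfrak q}}[\gamma]u_\Lambda=q^{-2n}[\varpi]\,e_{t_{\mathfrak q}\Lambda}.$$

*Proof* – The right side is $\sum_{\Lambda'}(1_{\mathfrak q\Lambda'}-1_{\mathfrak q\Lambda})$. A primitive $x\in\Lambda$ lies in exactly one $\mathfrak q\Lambda'$ if $\operatorname{ord}Q(x)\ge2$, and in none otherwise.

For $x=\varpi x'$ with $x'\in\Lambda$, we must count the isotropic lines orthogonal to $x'$ modulo $\mathfrak q$. Put $A=(q^{2n-2}-1)/(q-1)$. The count is

- $A$, if $x'$ is anisotropic modulo $\mathfrak q$;
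- $A+\chi(\mathfrak q)q^{n-1}$, if $x'$ is nonzero and isotropic modulo $\mathfrak q$;
- $A+\chi(\mathfrak q)q^{n-1}+q^{2n-2}$, if $x'\equiv0$.

The last number is the total number of neighbours. Comparing these values with the left side gives the identity. $\square$

Let $M_{\mathfrak q}$ be the cokernel of the injection
$$M^1_{\mathfrak q}=R[\varpi^{\mathbb Z}]\longrightarrow M^0_{\mathfrak q}=R[\varpi^{\mathbb Z}]e\oplus R[\varpi^{\mathbb Z}\times\Delta_{\mathfrak q}]u,\qquad 1\mapsto\Pi e-\sum_\gamma[\gamma]u .$$
It is free over $R$. Put $M=\bigotimes M_{\mathfrak q}$, $M^0=\bigotimes M_{\mathfrak q}^0$, $\Delta=\prod\Delta_{\mathfrak q}$ and $\mathbf u=\bigotimes u$.

By Lemma 4.2, both $\int$ and $\mathcal K$ are well defined on $M_{\mathfrak q}$. We have
$$\int e=1,\qquad\int u=\frac{2(1-q^{-2n})(1-q^{-2})}{q-1}\in(q-1)R. \tag{4.2}$$

We now map $\mathcal I^2\otimes M^0$ to $\mathcal S$. The element $(\Lambda,0)\otimes x$ goes to the product of the following local functions:

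- $x_\Lambda$ at $\Sigma$;
- $1_\Lambda-\ell_2^21_{\mathfrak l_2\Lambda}$ at $\mathfrak l_2$;
- $1_\Lambda$ at all other primes.

For $(0,\Lambda)\otimes x$, replace the factor at $\mathfrak l_1$ by $1_{\mathfrak l_1\Lambda}$. By Lemma 4.1, this gives a $T_\Sigma\times H_0$-equivariant map $\mathbf J\otimes M^0\to\mathbf S$.

Taking $\Sigma=\emptyset$ and integrating, we obtain from $o$ a class
$$\zeta\in H_D(H_0,R),$$
which is fixed from now on.

Let $\mathbf N\subset C_\bullet(H_0,\mathbf J)$ consist of all chains of degree greater than $D$ and of the $D$-cycles with class in $Ro$. The map $\mathbf N\to R[D]$ is a surjective quasi-isomorphism, and it kills the image of each $t_{\mathfrak q}$. Let $\mathbf M$ be $\mathbf N\otimes\bigotimes_{\mathfrak q}[M^1_{\mathfrak q}\to M^0_{\mathfrak q}]$, with the $\mathfrak q$-th differential changed to
$$1\mapsto\Pi e-\sum_\gamma[\gamma]u-q^{-2n}[\varpi]\,t_{\mathfrak q}e .$$
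By Lemma 4.2 we have $T_\Sigma$-equivariant maps of $R$-flat complexes
$$M[D]\longleftarrow\mathbf M\longrightarrow C_\bullet(H_0,\mathbf S). \tag{4.3}$$
The left arrow is a surjective quasi-isomorphism. The right arrow, followed by $\int$, induces $x\mapsto(\int x)\zeta$ on $H_D$.

### 4.3 Values on the cycles

Let $U_1\subset U$ have finite index, with fundamental class $[U_1]$. For $\Phi\in(M^0\otimes\mathcal A^{lc})^{U_1}$, put
$$\mathrm{cl}(\Phi)=[U_1]\otimes o\otimes\Phi\in H_{r-1}(U_1\times H_0,\mathbf S\otimes\mathcal A^{lc}).$$
If $\int\Phi=0$, the same formula defines a class with coefficients in $\mathbf S^0\otimes\mathcal A^{lc}$.

Let $\mathcal K_\Sigma\Phi$ be obtained by applying $\mathcal K$ at $\Sigma$ and taking the indicator function of the integers at all other primes outside $S$. With $\mathfrak a$ running over the integral ideals prime to $S$ and $\Sigma$, put
$$\widetilde{\mathcal K}\Phi=\prod_{i=1,2}(1-\ell_i^2Y_{\mathfrak l_i}^2)\sum_{\mathfrak a}\chi(\mathfrak a)Y_{\mathfrak a}\,\mathcal K_\Sigma\Phi. \tag{4.4}$$
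For a $U_1$-invariant function $\varphi$ on $F_{\mathbb A}^\times\times Z_p$, put
$$\mathrm{Sum}(\varphi,s)=\sum_{m\in(F_+^\times\cap Z^2)/U_1^2}\varphi(m,z(m))\,N(m)^{-s}.$$

**Proposition 4.3** – *Put $c_1=(\ell^{2n-2}-\ell)c_0$, and let $\Phi'\in(\mathcal S'\otimes\mathcal A^{lc})^{U_1}$. For suitable orientations, fixed once and for all,*
$$\mathrm{Dir}(\mathrm{cl}(\Phi),s)=c_1\,\mathrm{Sum}(\widetilde{\mathcal K}\Phi,s+1-n),\qquad\mathrm{Dir}'([U_1]\otimes\Phi',s)=\mathrm{Sum}(\Phi',s).$$

*Proof* – Fix $\Lambda$ and put $\Gamma=U_1\times\Gamma_\Lambda$. Consider a chain in $C_{r-1}(X)$ representing the product of $[U_1]$ with the relative fundamental class of the corresponding component of $\mathcal Y$. By (4.1), (2.3) and (2.4), it suffices to show that the $\Gamma$-translates of its signed cones add up to $1$ at each $x\in V\cap\mathcal C$. This sum depends only on the homology class.

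Remove from $\mathcal C$ a $\Gamma$-stable family of disjoint horoballs
$$\{y:P(y)>t_W\,N\langle y,e_W\rangle^2\},\qquad e_W\in W\setminus0,$$
whose closures avoid $x$. The quotient of the remainder by $\mathbb R_+\times\Gamma$ is a compact manifold carrying our class. Triangulate it barycentrically. Send the vertices equivariantly to $X$, with those on the horosphere of $W$ going to $X_W$. This gives a representing chain.

Take the straight-line homotopy from the inclusion to the resulting piecewise linear map. It moves each horosphere into the closure of its horoball, so the boundary avoids $x$. Each simplex stays inside a rational polyhedral cone contained in $\overline{\mathcal C}$. By (2.1), such a cone contains only finitely many points of $\Gamma x$. Hence the local degree at $x$ is defined throughout the homotopy, and equals $1$.

Finally, number the finitely many relevant vertices compatibly with the barycentric order, and give the infinitesimals suitable small real values. This identifies the local degree with the sum of the values $c(\sigma)(x)$. The second case is identical, with no horoballs. $\square$

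## 5. Rigidity of the residue

Fix $k\ge1$ and put $A=\mathbb Z/p^k$.

**Lemma 5.1** – *Let an abelian group $\Gamma$ act by translations on $\mathbb Z_p^m$. If $d$ of its elements act by $\mathbb Z_p$-linearly independent vectors, then $H_i(\Gamma,C(\mathbb Z_p^m,A))=0$ for $i<d$.*

*Proof* – As a space with an action of these $d$ elements, $\mathbb Z_p^m$ is the product of $\mathbb Z_p^d$ and a profinite set with trivial action. The difference operator is surjective on $C(\mathbb Z_p,A)$. Apply the Künneth formula, and then the Hochschild–Serre spectral sequence. $\square$

The group $T$ is dense in $Z_p$, so $H_i(T,\mathcal A_k)=0$ for $i<d$.

**Proposition 5.2** – *There exist a set $\Sigma$ of $d$ auxiliary primes, a subgroup $U_1\subset U$ of finite index, an element $\Phi\in(R[\Delta]\mathbf u\otimes\mathcal A^{lc})^{U_1}$ and a chain $w\in C_d(T_\Sigma,M\otimes\mathcal A_k)$ with the following properties.*

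*a) We have $\int\Phi=0$, and $\Phi$ is supported on $\{z\in Z_p:Nz\equiv1\bmod p^k\}$.*

*b) The boundary of $w$ is $[U_1]\otimes\Phi$.*

*c) The class of the cycle $\int w$ generates $H_d(T,\mathcal A_k)$.*

*Proof* – We first solve the problem in a model that does not depend on $F$. We then realize the model by Chebotarev's theorem.

*The model.* Let
$$\mathbb U=\Big\{x\in\mathbb Z^d:\sum x_i=0\Big\},\qquad\mathbb T=\mathbb U\times\pi_1^{\mathbb Z}\times\dots\times\pi_d^{\mathbb Z}.$$
Let $\mathbb B=C(\mathbb Z_p^d,A)$, where $\pi_i$ translates the $i$-th variable by $1$ and $\mathbb U$ acts trivially. Put
$$\mathbb M_i^\circ=A[\pi_i^{\mathbb Z}]\otimes C(\mathbb Z_p,A),\qquad\mathbb M_i=\big(A[\pi_i^{\mathbb Z}]e\oplus\mathbb M_i^\circ\big)\big/\big((1-\pi_i)^2e-1\otimes1\big).$$
Here $x\in\mathbb U$ fixes $e$ and translates $\mathbb Z_p$ by $x_i$, and $\pi_l$ acts trivially for $l\ne i$. Let $\mathbb M=\bigotimes\mathbb M_i$ and $\mathbb M^\circ=\bigotimes\mathbb M_i^\circ$. Define an invariant map $\int:\mathbb M\to A$ by sending $e$ to $1$ and $\mathbb M_i^\circ$ to $0$ in each factor.

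The kernel of $\int:\mathbb M/\mathbb M^\circ\to A$ has a finite filtration with quotients $\bigotimes_{i\in J}\mathbb M_i^\circ$, for proper subsets $J$ of $\{1,\dots,d\}$. By Shapiro's lemma,
$$H_\bullet\Big(\mathbb T,\ \bigotimes_{i\in J}\mathbb M_i^\circ\otimes\mathbb B\Big)=H_\bullet\Big(\mathbb U\times\prod_{i\notin J}\pi_i^{\mathbb Z},\ C(\mathbb Z_p^J\times\mathbb Z_p^d,A)\Big).$$
Because $J$ is proper, $\mathbb U\to\mathbb Z^J$ is surjective. The translations on the right therefore have rank $|J|+(d-|J|)=d$. By Lemma 5.1, the homology vanishes in degree $d-1$.

It follows that $[\pi_1,\dots,\pi_d]\otimes1\in H_d(\mathbb T,\mathbb B)$ lifts to $H_d(\mathbb T,(\mathbb M/\mathbb M^\circ)\otimes\mathbb B)$. The boundary of a lift lies in
$$H_{d-1}(\mathbb T,\mathbb M^\circ\otimes\mathbb B)=[\mathbb U]\otimes C(\mathbb Z_p^d\times\mathbb Z_p^d,A)^{\mathbb U}.$$
So there is a $d$-chain $w_0$ whose boundary has the form $[\mathbb U]\otimes\varphi(x_1+\dots+x_d,y)$, and such that $\int w_0$ is homologous to $[\pi_1,\dots,\pi_d]\otimes1$.

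The finitely many functions involved factor through $\mathbb Z/p^j$ in each variable, for some $j$. After increasing $j$ by $k$, we can lift $\varphi$ to an $R$-valued function with
$$\sum_{t\bmod p^j}\varphi(t,y)=0\quad\text{for every } y.$$

*Choice of the primes.* Fix an isomorphism $(x_1,\dots,x_d):U\to\mathbb U$, and let $\iota=[O^\times:U]$. Take $j_1\ge k$ so large that $4\iota p^j$ has order at least $p^j$ in $\mathbb Z/p^{j_1}$. Let $z_1,\dots,z_d$ be a basis of
$$Z_0=\{z\in Z_p:Nz\equiv1\bmod p^{j_1}\}.$$
This group contains $U$. We construct distinct primes $\mathfrak q_i=(\varpi_i)$, with $\varpi_i\in T$, such that:

1. each $\varpi_i$ is so close to $z_i^2$ that the $\varpi_i$ form a basis of $Z_0^2$;
2. some homomorphism $\Delta_{\mathfrak q_i}\to\mathbb Z/p^{j_1}$ equals $2\iota x_i$ on $U$ and kills $\varpi_l$ for every $l\ne i$.

Suppose $\mathfrak q_1,\dots,\mathfrak q_{i-1}$ have been chosen. Let $F_1$ be the narrow ray class field modulo $\mathfrak q_1\cdots\mathfrak q_{i-1}$ times a high power of $\prod_{\ell\in S}\ell$. Put
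$$\Xi=O^\times\varpi_1^{\mathbb Z}\cdots\varpi_{i-1}^{\mathbb Z},\qquad F_2=F_1(\Xi^{1/p^{j_1}}).$$

If $y\in F_1$ and $y^{p^{j_1}}=\xi\in\Xi$, then $y\bar y$ is fixed by the abelian group $\mathrm{Gal}(F_1/F)$. Hence $\xi^2\in\Xi^{p^{j_1}}$. By Kummer theory, every square in $\mathrm{Hom}(\Xi,\mu_{p^{j_1}})$ is therefore the Kummer character of an element of $\mathrm{Gal}(F_2/F_1)$.

Take an element of $T$ that is close to $z_i$ at $p$ and close to $1$ at the other primes of the modulus. Lift its Artin symbol to $g\in\mathrm{Gal}(F_2/F)$. Then $g$ fixes $\mu_{p^{j_1}}$, so the Kummer character of $g^2$ is a square. Modify $g^2$ by $\mathrm{Gal}(F_2/F_1)$ so that this character, written additively, is $\xi\mapsto2x_i(\xi^\iota)$ on $O^\times$ and is zero on $\varpi_1,\dots,\varpi_{i-1}$.

Choose $\mathfrak q_i$ with this Frobenius. It has a generator $\varpi_i$ as in (1) that is congruent to $1$ modulo the earlier primes. The power residue symbols then give (2).

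*Realization of the model.* Put $U_1=U^{2p^j}$, and identify it with $\mathbb U$ by $a^{2p^j}\mapsto x(a)$. By (2) and the choice of $j_1$, there are maps of sets
$$\mathrm{ind}_i:\Delta_{\mathfrak q_i}\to\mathbb Z/p^j$$
that are invariant under the $\varpi_l$ for $l\ne i$, and that turn the action of $x\in\mathbb U$ into translation by $x_i$. They can be chosen with fibres of equal size.

Send $\pi_i$ to $\varpi_i$ and $e$ to $e$. Send a function $f$ on $\mathbb Z/p^j$ to $\sum_\gamma f(\mathrm{ind}_i\gamma)[\gamma]u$. Since $q_i\equiv1\bmod p^k$, this maps the part of $\mathbb M$ of level $p^j$ equivariantly to $M/p^k$. It commutes with $\int$ by (4.2).

Identify $\mathbb Z_p^d$ with $Z_0^2$ through the basis $(\varpi_i)$, and extend functions by zero to $Z_p$. The group $U_1$ acts trivially on the functions of level $p^j$, since $U^2\subset Z_0^2$.

Let $w$ be the image of $w_0$, and put
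$$\Phi=\pm\sum_{\gamma\in\Delta}[\gamma]\mathbf u\otimes\varphi\Big(\sum_i\mathrm{ind}_i\gamma_i,\ \cdot\Big),$$
with the sign fixed by the orientations. Then a) and b) hold.

The class of $\int w$ is $[\varpi_1,\dots,\varpi_d]\otimes1_{Z_0^2}$. By Lemma 5.1 and Hochschild–Serre,
$$H_d(T,\mathcal A_k)=H_0\big(T,C(Z_p/Z_0^2,A)\big).$$
Since $T$ is dense in $Z_p$, this group is generated by $1_{Z_0^2}$. This proves c). $\square$

## 6. Determination of the residue

We compute $\kappa\int^*_\zeta\eta$ for the class $\zeta$ of §4.2. Put
$$c_2=\prod_{i=1,2}(1-\ell_i^{2-2n})\prod_{\mathfrak p\mid S}\big(1-\chi(\mathfrak p)N\mathfrak p^{-n}\big)\in\mathbb Q^\times .$$

**Step 1: The archimedean residue.** Take $\Sigma=\emptyset$, $U_1=U$ and $\Phi=1$. By Proposition 3.3 a) and (2.2), the residue of $\mathrm{Dir}(\mathrm{cl}(1),s)$ at $s=n$ is
$$\kappa\int^\infty_{[U]}\omega'\int^\infty_\zeta\eta.$$

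Apply Propositions 4.3 and 3.3 a) to $V'$. They show that $\mathrm{Sum}(Y_{\mathfrak a}1_O,s)$ has residue $N\mathfrak a^{-n}\int^\infty_{[U]}\omega'$ at $s=1$. Since $n\ge2$, we may sum over $\mathfrak a$ in (4.4) by dominated convergence. So the residue of $\mathrm{Dir}(\mathrm{cl}(1),s)$ also equals $c_1c_2\mathcal L_\infty\int^\infty_{[U]}\omega'$.

The last integral is nonzero by Dirichlet's unit theorem. Hence
$$\kappa\int^\infty_\zeta\eta=c_1c_2\,\mathcal L_\infty. \tag{6.1}$$

**Step 2: A finite substitute for the sum over $\mathfrak a$.** Fix $k$, and take $\Sigma,U_1,\Phi,w$ from Proposition 5.2. For large $t$, let $\mathcal G$ be the narrow ray class group modulo $\prod_{\ell\in S}\ell^t\prod_{\mathfrak q\in\Sigma}\mathfrak q$. Define $\theta\in\mathbb Q[\mathcal G]$ by
$$\psi(\theta)=\prod_{i=1,2}\big(1-\ell_i\psi(\mathfrak l_i)\big)\,L^{S\Sigma}(0,\psi)$$
for all characters $\psi$ of $\mathcal G$. The superscript removes the Euler factors at $S$ and $\Sigma$. We use two known results.

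- *Cassou-Noguès [CN], Deligne–Ribet [DR].* The element $\theta$ is integral. Evaluating it at the character $\chi N^{-n}$ modulo $p^t$ gives
$$\prod_{i=1,2}\big(1-\chi(\mathfrak l_i)\ell_i^{1-n}\big)\,L_p^{S\Sigma}(n,\chi\omega_p^{1-n})\pmod{p^t}.$$
- *Dasgupta–Spieß [DS].* We have $\theta\in\prod_{\mathfrak q\in\Sigma}I_{\mathfrak q}$, where $I_{\mathfrak q}\subset\mathbb Z[\mathcal G]$ is the ideal generated by the $[\alpha]-1$ with $\alpha\in F_{\mathfrak q}^\times$.

The group $F_{\mathbb A}^\times$ surjects onto $\mathcal G$. Lift $\theta$ to the corresponding product of ideals in $R[F_{\mathbb A}^\times]$. Multiply the lift by $\prod_i(1+\ell_i[\varpi_{\mathfrak l_i}])$, where $\varpi_{\mathfrak l_i}$ is a local uniformizer, and call the result $\Theta$. Let $[\alpha]$ act on functions by $\chi(\alpha)Y_\alpha$, and put
$$\beta(x)=\Theta\,\mathcal K_\Sigma x\qquad(x\in M).$$

By (2.3), for $\alpha\in F_{\mathfrak q}^\times$ the operator $\chi(\alpha)Y_\alpha-1$ turns $\mathcal Ke$ into a test function on $F_{\mathfrak q}$. The function $\mathcal Ku$ is already one, with compact support in $F_{\mathfrak q}^\times$. Thus $\beta$ is a map $M\to\mathcal S'$. It is $T_\Sigma$-equivariant by (2.3). Moreover,
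$$\int\beta(x)=\lambda\int x,\qquad\lambda=\Theta(\chi|\cdot|^n)\prod_{\mathfrak q\in\Sigma}\big(1-\chi(\mathfrak q)q^{-n}\big)^{-1}.$$
By the first result quoted above, $\lambda$ tends $p$-adically to $c_2\mathcal L_p$ as $t\to\infty$. Fix $t$ so large that
$$\lambda\equiv c_2\mathcal L_p\pmod{p^k}$$
and that $1_{Z^2}\mathcal K_\Sigma\Phi$ is invariant under the congruence subgroup defining $\mathcal G$.

**Step 3: Comparison of the values at $s=0$.** Expand $\mathrm{Sum}(\mathcal K_\Sigma\Phi,s+1-n)$ in the characters $\psi$ of $\mathcal G$. Since $\Phi$ involves only $\mathbf u$, the $\psi$-term is a Dirichlet polynomial times $L^{S\Sigma}(s+1-n,\psi)$. It is therefore holomorphic at $s=0$.

The operator $Y_\alpha$ multiplies this term by $\psi(\alpha)|\alpha|^s$. Passing to $\widetilde{\mathcal K}\Phi$ and to $\beta\Phi$ thus multiplies it, respectively, by
$$\prod_{i=1,2}\big(1-\ell_i^{2-2s}\psi(\mathfrak l_i)^2\big)\,L^{S\Sigma}(s,\chi\psi)\qquad\text{and}\qquad\Theta(\chi\psi|\cdot|^s).$$
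These two factors agree at $s=0$. Proposition 4.3 gives
$$\mathrm{Dir}(\mathrm{cl}(\Phi),0)=c_1\,\mathrm{Dir}'([U_1]\otimes\beta\Phi,1-n).$$
Both $\Phi$ and $\beta\Phi$ have integral zero, and both are supported where $N\equiv1\bmod p^k$. By (3.2),
$$\mathrm{Eis}(\mathrm{cl}(\Phi))\equiv c_1\,\mathrm{Eis}'([U_1]\otimes\beta\Phi)\pmod{p^k}. \tag{6.2}$$

**Step 4: The $p$-adic residue.** Let $y\in H_d(T,\mathcal A_k)$ be the class of $\int w$. The chain $\beta w$ has boundary $[U_1]\otimes\beta\Phi$ and integral $\lambda\int w$. So, modulo $p^k$,
$$[U_1]\otimes\beta\Phi=\lambda\,\partial y.$$

The left arrow of (4.3) is surjective with acyclic kernel, and this remains true after tensoring with $\mathcal A_k$. Hence $w$ lifts to a chain $\tilde w$ of $C_\bullet(T_\Sigma,\mathbf M\otimes\mathcal A_k)$ whose boundary is $[U_1]\otimes o\otimes\Phi$, for a fixed cycle representing $o$.

The cycle $\int\tilde w$ lies in $C_\bullet(T,\mathcal A_k)\otimes\tau_{\ge D}C_\bullet(H_0,R)$. Since $H_i(T,\mathcal A_k)=0$ for $i<d$, the homology of this complex in degree $r=d+D$ is
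$$H_d(T,\mathcal A_k)\otimes H_D(H_0,R).$$
By the last assertion of §4.2, the class of $\int\tilde w$ is $y\times\zeta$. Thus $\mathrm{cl}(\Phi)=\partial(y\times\zeta)$ modulo $p^k$, and (6.2) becomes
$$\mathrm{Eis}\,\partial(y\times\zeta)\equiv c_1c_2\,\mathcal L_p\ \mathrm{Eis}'\,\partial y\pmod{p^k}.$$

By Proposition 5.2 c), this congruence holds for *every* $y\in H_d(T,\mathcal A_k)$, and it no longer involves the auxiliary primes. Choose $a_1,\dots,a_d\in T$ that are independent in $Z_p$. Let $[a]\in H_d(T,R)$ be their product class, and take $y=[a]\otimes1$. Letting $k\to\infty$ and using Proposition 3.3 b) and (2.2), we get
$$\kappa\int^p_{[a]}\mu'\int^p_\zeta\eta=c_1c_2\,\mathcal L_p\int^p_{[a]}\mu'.$$
The period $\int^p_{[a]}\mu'$ is a nonzero multiple of $\det(\log_p\tau_ia_j)$, which is nonzero by the choice of the $a_j$. Therefore
$$\kappa\int^p_\zeta\eta=c_1c_2\,\mathcal L_p. \tag{6.3}$$

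Now combine (6.1) and (6.3) with Lemma 2.2, and put $c=c(\zeta)/(c_1c_2)$. This number is nonzero because $L(n,\chi)\ne0$. We have proved the following.

**Theorem 6.1** – *Let $K/F$ be a CM extension with character $\chi$, let $n\ge2$ be even, and let $p$ be any prime. There is $c\in\mathbb Q^\times$ such that*
$$L(n,\chi)\,\mathfrak D=c\,\mathrm{Reg}_\infty,\qquad L_p(n,\chi\omega_p^{1-n})\,\mathfrak D=c\prod_{\mathfrak p\mid p}\big(1-\chi(\mathfrak p)N\mathfrak p^{-n}\big)\,\mathrm{Reg}_p .$$

**Corollary 6.2** – *For the Artin motive of $\mathrm{Ind}_F^{\mathbb Q}\chi$, the $p$-adic formula conjectured in [BBJR, §3] holds for every even $n\ge2$ and every $p$. Its rational constant equals that of the complex formula.*

*Proof* – The regulators of [BBJR] are $a\,r_\infty$ and $a'r_p$, where $a,a'\in\mathbb Q^\times$ depend only on $n$ (cf. §2.4). It remains to check that $a=a'$.

Take $K=\mathbb Q(\sqrt{-3})$ and $p=3$. In this abelian case, the two constants are equal by [BBJR, §4]. Here $\chi=\omega_3$, so $L_3(n,\chi\omega_3^{1-n})$ is a value of the $3$-adic zeta function, which has no zero on $\mathbb Z_3$. Comparison with Theorem 6.1 gives $a=a'$. $\square$

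**Corollary 6.3** – *We have $\mathrm{Reg}_p\ne0$ if and only if $L_p(n,\chi\omega_p^{1-n})\ne0$. For given $K$ and $p$, the full conjecture of [BBJR] for this motive, including non-vanishing, holds for all but finitely many even $n$.*

*Proof* – The first assertion follows from Theorem 6.1. As $n$ runs through the even integers, only finitely many functions $L_p(s,\chi\omega_p^{1-n})$ occur. None is identically zero, so each has finitely many zeros in $\mathbb Z_p$. $\square$
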